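\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Min}{Min}

\begin{document}

\title{Isomorphisms and automorphisms of all 2--dimensional Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give generators for the groupoid of isomorphisms between Artin groups with connected 2--dimensional defining graphs. It follows that a 2--dimensional Artin group determines its defining graph up to twisting, and that its automorphism group is finitely generated. In large type the generators are those conjectured by Crisp. We also extend Crisp's theorem on abstract commensurators to large type graphs which contain triangles.
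\end{abstract}

\maketitle

\section*{Introduction and statement of results}

Let $\Delta$ be a finite simplicial graph whose edges $e=\{s,t\}$ have integer labels $m_e=m_{st}\ge2$. The \emph{Artin group} $G(\Delta)$ is generated by the vertices of $\Delta$, with one relation $sts\cdots=tst\cdots$ for each edge, both sides having $m_e$ letters. We write $x_e$ for the element represented by either side, and put $z_e=x_e$ or $x_e^2$ according as $m_e$ is even or odd.

\begin{defn}
The graph $\Delta$ is \emph{2--dimensional} if the labels $p,q,r$ of every triangle satisfy $1/p+1/q+1/r\le1$. A triangle giving equality is \emph{Euclidean}. Let $\cG$ be the class of connected 2--dimensional graphs with at least three vertices, and $\Iso(\cG)$ the groupoid of all isomorphisms $G(\Delta')\to G(\Delta)$ with $\Delta,\Delta'\in\cG$.
\end{defn}

An edge is \emph{large} if its label is at least 3, and $\Delta$ has \emph{large type} if all its edges are large. A vertex is \emph{large} if it lies on a large edge, and \emph{right-angled} otherwise. Crisp \cite{Cr} found generators for the part of $\Iso(\cG)$ coming from triangle-free graphs of large type. He conjectured that they suffice for all connected graphs of large type, and suggested that a similar result might hold for all 2--dimensional graphs. We prove both statements.

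\begin{thm}\label{T1}
If $\Delta\in\cG$ and $G(\Delta')\cong G(\Delta)$, then $\Delta'\in\cG$. The groupoid $\Iso(\cG)$ is generated by the isomorphisms (1)--(5) below.
\end{thm}

For a set $Y$ of vertices, $Y^\perp$ is the set of vertices joined to every member of $Y$ by an edge labelled 2. A \emph{pivot} is a vertex or a large edge, viewed as a set of vertices, and we put $x_{\{s\}}=s$. Note that $J^\perp=\emptyset$ when $J$ is a large edge. In (2)--(5), generators which are not mentioned are left alone.

\begin{enumerate}
\item \textbf{Graph isomorphisms} which preserve labels.

\item \textbf{Inversions.} Delete the edges labelled 2, choose a component of what remains, and invert all its vertices. Alternatively, if $t$ is a terminal vertex, with neighbour $s$, and $m_{st}$ is even, replace $t$ by $(sts)^{-1}$. The latter is a \emph{leaf inversion}.

\item \textbf{Twists.} Let $J$ be a pivot and $B$ a union of components of $\Delta\setminus(J\cup J^\perp)$. Conjugate the vertices of $B$ by $x_J^{\pm1}$. The new generators are the standard ones for a graph $\Delta'$ \cite{BMMN}. We have $\Delta'=\Delta$ unless $J$ is an odd edge, in which case the edges from $B$ to $J$ have their ends in $J$ exchanged. Graphs related by a sequence of such changes are \emph{twist equivalent}.

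\item \textbf{Transvections.} Let $t$ be a right-angled vertex and $w$ a word in the other generators which commutes with every neighbour of $t$. Replace $t$ by $tw$ or $wt$.

\item \textbf{Flips.} Let $\{a,b,c\}$ be a triangle with $m_{ab}=m_{bc}=4$ and $m_{ac}=2$, in which $c$ has valence two in $\Delta$. Replace $c$ by $(babc)^{-1}$.
\end{enumerate}

\begin{remark}
The flip $\theta$ is an automorphism. Indeed $d=babc$ commutes with $a$, and $(b^{-1}d)^2=aba\cdot cbc$ commutes with $b$, so $\theta$ respects the relations. Moreover $\theta^2$ is the twist conjugating $c$ by $z_{ab}$. When $\Delta$ is just the triangle, $\theta$ is one of the automorphisms of the affine group of type $\widetilde C_2$ found by Charney and Crisp \cite{CC}.
\end{remark}

\begin{thm}\label{T2}
Let $\Delta$ be any 2--dimensional graph.
\begin{itemize}
\item[(i)] An Artin group $G(\Delta')$ is isomorphic to $G(\Delta)$ if and only if $\Delta'$ is twist equivalent to $\Delta$.
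\item[(ii)] The group $\Aut(G(\Delta))$ is finitely generated.
\item[(iii)] If $\Delta\in\cG$, then an isomorphism $G(\Delta')\to G(\Delta)$ taking generators to conjugates of generators is a product of twists and graph isomorphisms.
\end{itemize}
\end{thm}

Twist equivalence classes are finite, so (i) solves the isomorphism problem whenever one of the two graphs is 2--dimensional. This was known for right-angled graphs \cite{Dr}, and for large type by Vaskou \cite{V1} and Martin--Vaskou \cite{MV}. For other 2--dimensional graphs, invariants have been found in \cite{V1,MV} and by Sartori \cite{Sa}. Part (iii) is the strong twist conjecture of \cite{JMS} for the class $\cG$. The twist conjecture for Coxeter groups has been proved by Fioravanti \cite{Fi}; we do not use it.

Generators for the automorphism group were known in the right-angled case \cite{Se,La}. In large type they were known for triangle-free graphs \cite{Cr}, complete graphs \cite{V2}, graphs with a twistless hierarchy terminating in twistless stars \cite{HOV}, and graphs with all labels at least 6 (see \cite{BMV,J1}). A large type graph admits no transvections or flips, and the remaining generators are Crisp's. Jones \cite{J1} observed that Crisp's conjecture implies the chunk rigidity assumed in \cite{J1,J2}. Those papers now give the following.

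\begin{cor}
Crisp's generators suffice for all large type graphs $\Delta\in\cG$. Each such group $G(\Delta)$ is chunk rigid, and $\Out(G(\Delta))$ is of type VF and satisfies the Tits alternative.
\end{cor}

\subsection*{Abstract commensurators}
Write $\Comm(G)$ for the group of isomorphisms between finite index subgroups of $G$, two being identified if they agree on a finite index subgroup. Write $\Delta_{333}$ for the triangle with all labels 3.

\begin{thm}\label{T3}
Let $\Delta,\Delta'\in\cG$ be of large type, and suppose that $\Delta$ has no separating vertex or edge.
\begin{itemize}
\item[(i)] If $G(\Delta)$ and $G(\Delta')$ are abstractly commensurable, then $\Delta\cong\Delta'$ as labelled graphs.
\item[(ii)] Suppose that $\Delta\ne\Delta_{333}$, and that no nontrivial label preserving automorphism of $\Delta$ fixes the star of a vertex pointwise. Then $\Comm(G(\Delta))=\Aut(G(\Delta))$.
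\end{itemize}
\end{thm}

This is \cite[Theorem 3]{Cr} without the triangle-free hypothesis. Huang, Osajda and Vaskou \cite{HOV} treated graphs with a twistless hierarchy as above, and pairs of such graphs without separating vertices or edges whose labels are at least 6. We make no claim about commensurators in the presence of the label 2, or about the description of a kernel in \cite[Theorem 2]{Cr}. The isomorphism problem in higher dimensions remains open.

\subsection*{Method}
Like Crisp, we recognise the generators by their centralisers (Sections \ref{sCNVA} and \ref{sRed}) and then study circuits in a graph $\Theta$ of fixed sets (Section \ref{sCirc}). In place of his isometrically embedded circuits we use circuits which are not consequences of shorter ones, a homotopical version of the relevant cycles of graph theory \cite{Vi}. These are controlled by a Gauss--Bonnet inequality. In place of his decomposition into chunks we use a CAT(0) square complex in which the twists appear as hyperplanes (Sections \ref{sX} and \ref{sAut}).

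Several ingredients have precedents. Gauss--Bonnet was applied to cycles of fixed trees in \cite{BMV,Sa}. Periodic flats and the arrows on them were studied by Martin--Przytycki \cite{MP} and Vaskou \cite{V1,V2}, and Section \ref{sCNVA} overlaps with their work. The square complex is related to Scott's mock Artin groups \cite{Sc}. Shortening a generating set by twists is a method from Coxeter groups \cite{MW}, and actions on trees were used for separating vertices in \cite{JMS}.

\section{The Deligne complex $\D$}\label{sD}

Fix $\Delta\in\cG$, with vertex set $S$, and put $G=G(\Delta)$. We write $C(\cdot)$ for centralisers in $G$. For $Y\subset S$, the subgroup $G(Y)$ generated by $Y$ is the Artin group of the full subgraph on $Y$, and $G(Y)\cap G(Y')=G(Y\cap Y')$ \cite{vdL}. Let $[s]$ be the set of vertices joined to $s$ by a path of odd edges. There is a homomorphism $\chi_s\colon G\to\Z$ equal to 1 on $[s]$ and to 0 on the other generators. Hence $[s]$ is the set of generators conjugate to $s$. Let $\ell\colon G\to\Z$ send every generator to 1.

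A \emph{reflection} is a conjugate of a generator. A \emph{standard pair} is a conjugate of an edge $\{s,t\}$, and the subgroup which it generates is an \emph{edge subgroup}. Both inherit the label $m_{st}$.

The vertices of $\D$ are the cosets $g$, $g\la s\ra$ and $gG(e)$, said to have rank 0, 1 and 2. For each $g\in G$ and each edge $e=\{s,t\}$ there is a Euclidean quadrilateral with vertices $g,g\la s\ra,gG(e),g\la t\ra$. Its angles are $\pi-\pi/m_e$, $\pi/2$, $\pi/m_e$, $\pi/2$, and its sides at $g$ have length 1. The quadrilaterals at $g$ form the \emph{chamber} $gK$, a cone over $\Delta$, which we often just call $g$. A \emph{gallery} is a sequence of chambers $g_i=g_{i-1}s_i^{k_i}$ with $s_i\neq s_{i+1}$ and nonzero \emph{exponents} $k_i$. Reduced paths in the link of $gG(e)$ correspond to galleries in the letters of $e$. We quote four facts.

\begin{itemize}
\item[(D1)] The complex $\D$ is CAT(0), and $G$ has cohomological dimension 2 \cite{CD}. Every element of $G$ is elliptic or hyperbolic on $\D$ \cite{Br}.
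\item[(D2)] All nontrivial powers of a reflection $r$ have the same fixed set $F_r$. It is a convex subtree of the 1--skeleton, with vertices of ranks 1 and 2. An element of $G(e)$ which is not conjugate in $G(e)$ to a power of a generator fixes only the vertex $G(e)$ \cite[Lemma 8]{Cr}.
\item[(D3)] Let $e$ be large and $s\in e$. The centre of $G(e)$ is $\la z_e\ra$, and noncentral elements have virtually abelian centralisers in $G(e)$. The centraliser of $s$ in $G(e)$ is $\la s,z_e\ra\cong\Z^2$. Distinct reflections of $G(e)$ do not commute \cite[Lemma 7]{Cr}.
\item[(D4)] A closed gallery round a rank 2 vertex of label $m$ has at least $2m$ steps. If it has exactly $2m$, then up to cyclic permutation its exponents are $(k,l,-k,-l)$ when $m=2$. When $m\ge3$ they are $(n,1,\dots,1,-n,-1,\dots,-1)$, with $m-1$ entries in each run \cite[Lemma 39]{Cr}.
\end{itemize}

An edge between vertices of ranks 1 and 2 lies in exactly one tree $F_r$ and has stabiliser $\la r\ra$. So distinct trees share at most one point, and $C(r^k)=C(r)$ for $k\ne0$. Two commuting reflections have a common fixed point. By (D3), if they are distinct they form a standard pair of label 2.

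By convexity, a gallery round a vertex of label $m$ which joins two edges of $F_r$ has at least $m$ chambers. Furthermore:
\begin{itemize}
\item[(D5)] If it has exactly $m$ chambers, its $m-1$ exponents have the same sign.
\end{itemize}
Indeed, together with its image under $r^2$ it forms a closed gallery of $2m$ steps with two exponents $\pm2$, and (D4) applies.

\subsection*{Faces and arrows}
Let $R$ be a flat plane in $\D$, or a reduced disc diagram in $\D$ with no rank 0 vertex on its boundary. The quadrilaterals round a rank 0 vertex of $R$ form a \emph{face}. The boundary of a face follows a reduced closed walk in $\Delta$, called its \emph{type}. The angle at the centre is the sum of $\pi-\pi/m_e$ along this walk. It is at least $2\pi$. Equality holds only if the type is a Euclidean triangle or a square with all labels 2, and then we call the face \emph{Euclidean}.

Suppose that every rank 1 vertex of $R$ has angle $2\pi$, or $\pi$ if it is on the boundary. Then $R$ is tiled by its faces, which are polygons with rank 2 vertices as corners. Two faces sharing a side lie in different chambers $g$ and $gs^k$, where we may take $k>0$. Give that side the \emph{weight} $k$ and a transverse \emph{arrow} from $g$ to $gs^k$. A corner of a face is \emph{extremal} if both its sides are interior to $R$, and their arrows both enter or both leave the face.

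\begin{itemize}
\item[(F1)] An interior rank 2 vertex of angle $2\pi$ has exactly two extremal corners. Opposite sides at this vertex have equal weights, and their arrows point to the same side of the line which they form. This is immediate from (D4).
\item[(F2)] A triangular face with three interior sides has three extremal corners if it is a source or a sink, and one otherwise.
\item[(F3)] Two adjacent Euclidean faces are both squares, or are triangles of the same type. This is because their types share two consecutive edges.
\end{itemize}

In particular a flat is tiled by squares, or carries the Coxeter tiling of a single Euclidean triangle $\tau$. In the second case its chambers lie in one coset of $G(\tau)$. The lines of these tilings are called \emph{walls}. Weight and arrow are constant along a wall.

\section{The ribbon complex $X$}\label{sX}

Call two distinct pivots \emph{orthogonal} if they are vertices joined by an edge labelled 2, or if one is a vertex of the other. If $s\in J\cup J^\perp$, then $s^*=x_J^{-1}sx_J$ is again in $J\cup J^\perp$.

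\begin{defn}
The \emph{ribbon complex} $X$ has vertex set $G$ and an edge from $g$ to $gx_J$ for each pivot $J$. This edge has the \emph{label} $gG(J)g^{-1}$. At each vertex there is one square for each relation $st=ts$ with $m_{st}=2$, and one for each relation $sx_e=x_es^*$ with $e$ large and $s\in e$.
\end{defn}

The link of a vertex has vertices $J^+$ and $J^-$ for each pivot $J$. The vertices $I^\pm$ are joined to the vertices $J^\pm$ exactly when $I$ and $J$ are orthogonal. There are no triangles, so the universal cover $\widehat X$ is a CAT(0) square complex. Opposite edges of a square have equal labels, so the hyperplanes of $\widehat X$ are labelled. The labels of two crossing hyperplanes are generated by two distinct commuting reflections, or else one is a large edge subgroup and the other is generated by a reflection in it.

For a reflection $r$, let $X(r)$ be the union of the squares having an edge labelled $\la r\ra$. Its vertices are the $g$ with $g^{-1}rg\in S$. Part (iii) of the next lemma is due to Godelle \cite{Go}.

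\begin{lemma}\label{Lrib}
\begin{itemize}
\item[(i)] The subcomplex $X(r)$ is locally convex. It is a product $\R\times T_r$, where $T_r$ is a tree and $r$ acts by unit translation on the first factor.
\item[(ii)] If $\{r,r'\}$ is a standard pair, then $X(r)\cap X(r')$ is a plane when the label is 2. Otherwise it is a line of edges labelled $\la r,r'\ra$.
\item[(iii)] If $u,v\in S$ and $gvg^{-1}=u$, then $g$ is a \emph{ribbon}: there are $u=u_0,\dots,u_n=v$ in $S$ and pivots $J_i$ with
\[g=x_{J_1}^{\epsilon_1}\cdots x_{J_n}^{\epsilon_n},\qquad \epsilon_i=\pm1,\qquad u_i\in J_i\cup J_i^\perp,\qquad x_{J_i}^{\epsilon_i}u_ix_{J_i}^{-\epsilon_i}=u_{i-1}.\]
For $s\in S$ we have $C(s)\cong\la s\ra\times F$, where $F$ is free of rank $1+\sum_{v\in[s]}(\mathrm{valence}(v)-1)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Local convexity holds because links have no triangles. The edges labelled $\la r\ra$ form lines $g\la s\ra$, one for each rank 1 vertex of $F_r$, and the squares form strips between these lines. So $X(r)=\R\times T_r$ for a graph $T_r$.

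Let $gsg^{-1}=r$ and $e=\{s,t\}$. Put $J=e$ if $e$ is large, and $J=\{t\}$ otherwise. By (D3), the elements of $G(e)$ which conjugate $s$ to a generator are the $s^ix_J^j$, and this expression is unique. So the neighbours of $gG(e)$ in $F_r$ are indexed by $j\in\Z$, and the strips join consecutive ones. Thus $T_r$ is obtained from $F_r$ by replacing the star of each rank 2 vertex by a line, and it is a tree.

(ii) Let $g$ be a common vertex. The generators $g^{-1}rg$ and $g^{-1}r'g$ satisfy a relation, so they span an edge $e$, and $gG(e)$ is the point $F_r\cap F_{r'}$. Hence all common vertices lie in this coset. They fill it if $m_e=2$. Otherwise they form $g\la x_e\ra$, by (D3).

(iii) Both $1$ and $g$ lie in the connected complex $X(u)$, and a path between them spells a ribbon. The group $C(s)/\la s\ra$ acts freely on $T_s$. The quotient graph has vertex set $[s]$, and one edge for each pair $(v,e)$ with $v\in[s]\cap e$.
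\end{proof}

Let $\Lambda$ be the graph whose vertices are the reflections and whose edges are the standard pairs. Let $\widehat\Lambda$ have as vertices the lifts to $\widehat X$ of the complexes $X(r)$, which are convex subcomplexes. Join two lifts if they meet and lie over a standard pair. By (i) and (ii), $\widehat\Lambda\to\Lambda$ is a regular covering with deck group $\pi_1(X)$. The lifts through a vertex of $\widehat X$ span a copy of $\Delta$, and every edge of $\widehat X$ lies in a lift. Hence $\widehat\Lambda$ is connected.

\section{CNVA elements and flats in $\D$}\label{sCNVA}

Following \cite{Cr}, a nontrivial element is \emph{CNVA} if its centraliser is not virtually abelian. By Lemma \ref{Lrib}, a generator is CNVA unless it is a terminal vertex on an even edge. By (D2) and (D3), if $e$ is large and $k\ne0$ then $C(z_e^k)=G(e)$, and the noncentral CNVA elements of $G(e)$ are conjugate in $G(e)$ to powers of generators.

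A group has \emph{product form} if it is $\Z\times F$ with $F$ free and nonabelian. In such a group, every root of a central element is central. Centralisers of CNVA reflections have product form. Large edge subgroups do not, since a power of $st$ is central.

We now describe two families of hyperbolic CNVA elements. The first lemma is an analogue of Servatius' centraliser theorem \cite{Se}. A set of vertices is \emph{independent} if no two of them are adjacent.

\begin{lemma}\label{Lfree}
Let $N\subset S$ be independent, with $|N|\ge2$. Let $w$ be a cyclically reduced element of the free group $G(N)$ involving every letter of $N$. Then $w$ is hyperbolic and $C(w)=\la w_0\ra\times G(N^\perp)$, where $w_0$ is the maximal root of $w$ in $G(N)$. In particular, $G(N)$ and its commutator subgroup both have centraliser $G(N^\perp)$.
\end{lemma}

\begin{proof}
We may assume that $w=s_1^{k_1}\cdots s_n^{k_n}$, with cyclically consecutive letters distinct. The bi-infinite path $\gamma$ through $1,\la s_1\ra,s_1^{k_1},s_1^{k_1}\la s_2\ra,\dots$ has all angles at least $\pi$. So it is an axis of $w$.

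Let $h\in C(w)$ with $h\gamma\neq\gamma$. The two axes bound a flat strip. At a rank 0 vertex of $\gamma$, the strip gives a path of length $\pi$ from $s_i$ to $s_{i+1}$ in the link $\Delta$. This path must consist of two edges labelled 2, with a common vertex $t$. The links at the rank 1 vertices show that $t$ does not depend on $i$, so $t\in N^\perp$.

Since $h\gamma$ contains rank 0 vertices, the strip contains this row of unit squares and continues beyond it. By (D4), the next row of unit squares is bounded by $t^k\gamma$ for some $k$. Induction on the width gives $h\gamma=v\gamma$ with $v\in G(N^\perp)$. Then $v^{-1}h$ takes the vertex $1$ to a vertex of $\gamma$, so it lies in $G(N)$. This gives $C(w)$. For the last statement, choose $w$ in the commutator subgroup, whose centraliser in $G(N)$ is trivial.
\end{proof}

Next let $\tau=\{a,b,c\}$ be a Euclidean triangle, with Coxeter group $W(\tau)$. Follow a wall of the Coxeter tiling for one period, through the triangles which touch it on one side, and record the types of the sides crossed. We call the resulting positive word a \emph{wall word}. It represents a translation in $W(\tau)$, and it commutes in $G$ with the generator corresponding to the wall. Up to conjugacy in $G(\tau)$, the wall words are as follows.
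\[
\begin{array}{c|l}
(m_{ab},m_{bc},m_{ac})&\text{wall words}\\ \hline
(3,3,3)&(abc)^2,\qquad (bac)^2\\
(4,4,2)&d=bab\cdot c,\qquad aba\cdot cbc=(abc)^2\\
(6,3,2)&babab\cdot c=(ba)(bac)^2(ba)^{-1},\qquad ababa\cdot cb\cdot a\cdot bc=(ababc)^2
\end{array}
\]

\begin{lemma}\label{Lwall}
Let $y$ be a wall word of $\tau$, and let $k\neq0$.
\begin{itemize}
\item[(i)] The element $y$ is hyperbolic and $C(y^k)\le G(\tau)$. There is a conjugate $y'$ of a wall word of $\tau$ with $\la y,y'\ra\cong\Z^2$.
\item[(ii)] Unless $y$ is conjugate to $d$, the group $C(y^k)$ is neither virtually abelian nor of product form.
\item[(iii)] In the case $(4,4,2)$, the group $C((abc)^{2k})=\la b,d\ra$ is isomorphic to $G(b,c)$. Also $C(d^k)=\la d\ra\times\la a,bcb^{-1}\ra$, where the second factor is free of rank 2.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $\xi_1$ be the direction of the translation defined by $y$. Let $\xi_2$ be an adjacent wall direction, and let $\xi$ lie strictly between them. Give every wall of the Coxeter tiling weight 1 and the arrow determined by $\xi$. The gallery round each vertex then reads a defining relation, so the tiling maps to $\D$. The map is a section of the distance nonincreasing projection from $\D$ to the corresponding complex for the Coxeter group. So its image is a flat $E$.

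The translations in $W(\tau)$ preserve the arrows, so they lift to a subgroup $\Z^2$ of $G(\tau)$ acting on $E$. Moving in the direction $\xi_i$, one crosses all walls positively. Hence the minimal translations in these two directions lift to $y$ and to a conjugate $y'$ of a wall word.

We have $E\subset\Min(y^k)=\R\times T$, where $T$ is an $\R$--tree \cite[II.6.8]{BH}. Given $h\in C(y^k)$, some flat in $\R\times T$ shares a half-plane with each of $E$ and $hE$. By (F3), the chambers of these three flats lie in one coset of $G(\tau)$. So $h\in G(\tau)$.

(ii) By the table, $y$ is conjugate to $x^2$, where $x$ is a positive word of odd length. Then $x^2$ commutes with a reflection $r$ whose wall is parallel to the translation $x^2$. In $W(\tau)$, wall words are reduced, and conjugate translations have equal lengths. So the word $x^2$ is reduced. The image of $x$ is a glide reflection. Its axis is not the wall of $r$, since otherwise the gallery $x^2$ would cross that wall twice.

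Hence the images of $r$ and $xrx^{-1}$ are reflections in distinct parallel walls, and do not commute. As $C(r^j)=C(r)$, no nontrivial powers of $r$ and $xrx^{-1}$ commute in $G$. So $C(x^{2k})$ is not virtually abelian, and $x$ is a noncentral root of a central element.

(iii) In $G(\tau)$, the centraliser of $z_{bc}^k$ is $G(b,c)$. By the proof of Lemma \ref{Lrib}, the centraliser of $c^k$ is the product of $\la c\ra$ and the free group on $a$ and $bcba$. Apply the flip of $G(\tau)$. It sends $c$, $z_{bc}$ and $bcba$ to $d^{-1}$, $(abc)^{-2}$ and $bc^{-1}b^{-1}$. Now use (i).
\end{proof}

\begin{prop}\label{Pcnva}
Every CNVA element $g$ is conjugate to one of the following:
\begin{itemize}
\item[(a)] a power of a generator;
\item[(b)] a power of $z_e$, with $e$ large;
\item[(c)] a power of a wall word;
\item[(d)] an element $w$ as in Lemma \ref{Lfree}, with $|N^\perp|\ge2$.
\end{itemize}
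\end{prop}

\begin{proof}
If $g$ is elliptic, (D2) and (D3) give (a) or (b). Suppose that $g$ is hyperbolic. Then $\Min(g)=\R\times T$ for an $\R$--tree $T$, and $C(g)$ preserves the splitting, acting by translations on $\R$.

The stabiliser in $C(g)$ of a point of $T$ is abelian. Indeed, either it acts faithfully on the corresponding axis, or this axis lies in some $F_r$ and the stabiliser is a central extension of $\Z$ by a subgroup of $\la r\ra$. If all elements of $C(g)$ were elliptic on $T$, every finitely generated subgroup would fix a point, and $C(g)$ would be abelian. So some $h\in C(g)$ has an axis in $T$, and $\la g,h\ra$ acts cocompactly by translations on a flat $E$.

The stabiliser of $E$ permutes its faces freely, so it is virtually abelian. Hence $C(g)$ does not preserve the axis of $h$, and some ray in $T$ branches off this axis. Thus there is an axis $l\subset E$ of $g$ along which three flat half-planes meet, two of them forming $E$. The line $l$ must lie in the 1--skeleton.

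If $E$ is tiled by squares, then $l$ is parallel to their sides, so $g$ translates along a row of squares. The two edges of the row have constant types $a\ne b$. The gallery along the row spells a conjugate of $g$ in letters of $\{a,b\}^\perp$, which is an independent set. This is case (d).

Suppose that $E$ is tiled by triangles. Then $l$ is a wall. The three faces along a side of $l$ lie in distinct chambers, so in one of the three flats formed by the half-planes, $l$ has weight at least 2. By (D4), at each vertex of $l$ the other walls all point towards the same end of $l$. They have weight 1 if the label of the vertex is at least 3. This holds in one half-plane of $E$, and so in $E$ by (F1).

The triangulated torus $E/\la g,h\ra$ has twice as many faces as vertices. By (F1) and (F2), no face is a source or a sink. If the walls at two consecutive vertices of $l$ pointed towards opposite ends, one of the two faces on the side between these vertices would be a source or a sink. So all walls crossing $l$ point towards the same end.

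Finally, consider a wall $l'$ which crosses $l$ at a vertex of label 2. It passes through a vertex of label 4 or 6, and one of the walls at that vertex is parallel to $l$. In the gallery round that vertex, the exponent at $l'$ has the same sign as both its neighbours. By (D4), $l'$ has weight 1. So the gallery along $l$ has all exponents $1$, or all $-1$. It spells a conjugate of $g$, which gives (c).
\end{proof}

\section{Reduction to compatible bases}\label{sRed}

A \emph{basis} of $G$ is the image $U$ of the standard generators under an isomorphism from an Artin group to $G$. Its graph is written $\Delta_U$, and a prefix, as in ``$U$--reflection'', shows which basis is meant.

\begin{lemma}\label{Lbasis}
For every basis $U$ we have $\Delta_U\in\cG$.
\end{lemma}

\begin{proof}
A triangle with $1/p+1/q+1/r>1$ generates a subgroup containing $\Z^3$, which (D1) excludes. An Artin group is freely indecomposable exactly when its graph is connected, so $\Delta_U$ is connected. If $|U|\le2$, then $G$ has nontrivial centre and $H_1(G)$ has rank at most 2. The second property forces $\Delta_S$ to have a large edge $e$. Then the centre of $G$ lies in $C(z_e)=G(e)$, hence in $\la z_e\ra$. This is impossible, since $C(z_e^k)\ne G$ for $k\neq0$.
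\end{proof}

The substitutions (2)--(5) are \emph{moves} on bases. Each can be undone by moves, and automorphisms carry moves to moves. So the automorphisms $\alpha$ for which $\alpha(U)$ can be reached from $U$ by moves form a group. This group contains the inner automorphisms. A twist replaces every vertex and every edge by a conjugate.

We shall also use the following consequence of the definitions. Let $B$ be a component of $\Delta_U\setminus\{v\}$, and let $g$ be a ribbon with $gvg^{-1}=v'$ whose pivots avoid $B$. Then conjugation of $B$ by $g$ is a sequence of twists, one for each letter of $g$. It detaches $B$ from $v$ and attaches it to $v'$. We call this \emph{sliding} $B$.

Two bases are \emph{compatible} if they have the same standard pairs. The aim of this section is the following.

\begin{prop}\label{Pcomp}
Any two bases $S$ and $U$ can be made compatible by moves. If $U$ consists of $S$--reflections, they are already compatible.
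\end{prop}

\subsection{Large edge subgroups}

\begin{lemma}\label{Lflip}
Suppose that $e$ is a large edge of $\Delta_U$ and that $G(e)$ is not an $S$--edge subgroup. Then:
\begin{itemize}
\item[(i)] some $u\in e$ is $S$--hyperbolic, and a flip replaces it by an $S$--elliptic element;
\item[(ii)] some large vertex of $\Delta_S$ is $U$--hyperbolic.
\end{itemize}
\end{lemma}

\begin{proof}
Apply Proposition \ref{Pcnva}, for the basis $S$, to $z_e$. Its centraliser $G(e)$ does not have product form, which excludes (a) and (d). The hypothesis excludes (b). So, after conjugating $S$, the element $z_e$ is a power of a wall word $y$ of a triangle $\{a,b,c\}\subset S$.

The element $y'$ of Lemma \ref{Lwall} is a noncentral CNVA element of $G(e)$. It is therefore a power of a $U$--reflection, and its centraliser has product form. By Lemma \ref{Lwall}, the triangle has type $(4,4,2)$, and we may take $y=(abc)^2$. Thus $G(e)=\la b,d\ra$ and $m_e=4$. Now $d$ is noncentral and CNVA, so after a further conjugation it is a power of some $u\in e$. Hence $u$ is $S$--hyperbolic, and
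\[C(u)=\la d\ra\times\la a,c_1\ra,\qquad c_1=bcb^{-1}.\]
The rank formula in Lemma \ref{Lrib}, with the fact that $e$ is even, shows that $u$ has valence two. It also shows that any other vertex in $[u]$ is a terminal vertex on an odd edge. In particular at most one edge labelled 2 meets $[u]$, and it has the form $\{u,t\}$ with $t\notin[u]$.

The $S$--reflections $a$ and $c_1$ have centralisers of product form. If one of them is $U$--elliptic, it is a power of a $U$--reflection $r\neq u$ which commutes with $u$. Then $\{u,r\}$ is conjugate to $\{u,t\}$, so $r$ is conjugate to $t$ in $C(u)$. But $a$ and $c_1$ are independent in $H_1(C(u))$. So one of them, say $g$, is $U$--hyperbolic. This proves (ii).

Apply Proposition \ref{Pcnva}, for the basis $U$, to $g$. We have $u\in C(g)$ and $\chi_u(u)=1$. In case (d) the set $[u]$ would therefore meet $N\cup N^\perp$, every vertex of which lies on two edges labelled 2. So we are in case (c). By Lemma \ref{Lwall}, $g$ is conjugate to a power of $d'=b'a'b'c'$, for a triangle $\{a',b',c'\}\subset U$ of type $(4,4,2)$, and $[u]$ meets this triangle.

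By valence, $u$ itself lies in the triangle and $[u]=\{u\}$. If $u=b'$, then $\chi_u$ would take only even values on $C(g)$, by Lemma \ref{Lwall}(iii). So $u$ is $a'$ or $c'$, and there is a flip at $u$. It replaces $u$ by a conjugate of $d'^{-1}$, which is $S$--elliptic because $g$ is.
\end{proof}

Each such flip reduces the number of $S$--hyperbolic elements of $U$. So we may assume that every large $U$--edge subgroup is an $S$--edge subgroup. Then all large vertices of $\Delta_U$ are $S$--elliptic. Part (ii), with the two bases exchanged, now shows that $S$ and $U$ have the same large edge subgroups.

\subsection{Large edges}
Let $\{u,u'\}$ be a large edge of $\Delta_U$, with $u'$ not terminal. The subgroup $P=\la u,u'\ra$ is generated by an $S$--standard pair $\{a,b\}$. The labels agree, because $P$ modulo its centre is $\Z_2*\Z_m$ for odd $m$ and $\Z*\Z_{m/2}$ for even $m$. As $u'$ is CNVA, we may assume that it is conjugate in $P$ to a power of $b$.

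The automorphisms of $P$ are described in \cite{GHMR}. Up to an inner automorphism, each is the identity or the inversion of both generators when $m$ is odd. When $m$ is even, each has the form $ab\mapsto(ab)^\epsilon$, $b\mapsto b^\delta(ab)^j$ with $\epsilon,\delta=\pm1$.

Apply this to the automorphism $(a,b)\mapsto(u,u')$. In the even case, the class of $u'$ in $H_1(P)=\Z^2$ shows that $j=0$. If $\epsilon=\delta$, then $\{u,u'\}$ is conjugate to $\{a^\delta,b^\delta\}$. If $\epsilon=-\delta$, then $u$ has class $\pm(1,2)$, so it is not CNVA. It is therefore a terminal vertex, and the leaf inversion at $u$ changes the sign of $\epsilon$.

After leaf inversions, then, every large edge of $\Delta_U$ is an $S$--standard pair or the inverse of one. The sign is the value of $\ell$, taken with respect to $S$, at either endpoint. So it is the same for large edges which meet. After further inversions, every large edge of $\Delta_U$ is an $S$--standard pair.

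\subsection{Right-angled vertices}
We use a theorem of Fouxe-Rabinovitch \cite{FR}. Let $H=H_1*\dots*H_k*F$, where $F$ is free on $N_0$. Then the group of automorphisms of $H$ which restrict to a conjugation on each $H_i$ is generated by the following:
\begin{itemize}
\item inversion of some $t\in N_0$;
\item left or right multiplication of some $t\in N_0$ by an element of some $H_j$ or of $N_0\setminus\{t\}$;
\item conjugation of one $H_i$ by an element of some $H_j$ or of $N_0$.
\end{itemize}
This is usually stated for freely indecomposable noncyclic $H_i$. The general case follows by replacing each nontrivial $H_i$ with $H_i\times\Z$, and then killing the new factors.

\begin{lemma}\label{Lexch}
Suppose that $S$ and $U$ have the same large edge subgroups. Let $L\subset U$ and $L'\subset S$ generate the same subgroup $M$, and assume one of the following:
\begin{itemize}
\item[(a)] $L$ and $L'$ are independent sets with at least two elements;
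\item[(b)] $L=L'=\{s\}$, and in neither graph is a vertex of $[s]\setminus\{s\}$ separating.
\end{itemize}
Let $N_0\subset U$ consist of the right-angled vertices whose set of neighbours is $L$, and define $N_0'\subset S$ similarly. Then an automorphism realised by moves on $U$ takes $N_0$ onto $N_0'$, and takes every other vertex and every large edge of $\Delta_U$ to a conjugate.
\end{lemma}

\begin{proof}
Let $B_1,\dots,B_k$ be the components of $\Delta_U\setminus L$ other than the points of $N_0$. Put $C=C(M)$, $Z=C\cap M$ and $C_i=C\cap G(B_i\cup L)$. Then
\[C/Z=C_1/Z*\dots*C_k/Z*F(N_0).\]
In case (a) this holds because $C$ is free on $L^\perp$, by Lemma \ref{Lfree}. In case (b) it holds because the graph $T_s/C(s)$ is a corresponding wedge at $s$. Define $B_j'$ and $C_j'$ in the same way from $S$.

The group $G$ is the fundamental group of a graph of groups with all edge groups $M$. There is a central vertex with group $M$, an edge from it to a vertex with group $G(B'_j\cup L')$ for each $j$, and a loop for each element of $N_0'$. Let $\cB$ be the Bass--Serre tree. The $C$--translates of a fundamental domain form a subtree $\cB_0$, all of whose edges have stabiliser $M$. The stabilisers in $C$ of its vertices are $Z$ and conjugates of the $C_j'$. In case (b), $\cB_0=\Fix(s)$.

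We claim that each $C_i$ fixes a vertex of $\cB_0$. For $v\in U$, let $Y_v\subset\cB$ be its fixed tree or its axis. Large edge subgroups are elliptic on $\cB$, and the other edges of $\Delta_U$ join commuting elements. So $Y_v$ meets $Y_{v'}$ whenever $v$ and $v'$ are adjacent.

Suppose that $v\notin L$ and that $Y_v$ contains an edge of $\cB_0$. Since $v\notin M$, the element $v$ is hyperbolic on $\cB$, and so right-angled. For each neighbour $v'$, some $v^iv'^j$ with $j\ne0$ fixes the axis $Y_v$, and so lies in $G(L)$. It follows that $v'\in L$. We conclude that, unless $B_i$ is a single right-angled vertex, all the $Y_v$ with $v\in B_i$ project to the same vertex $p$ of $\cB_0$.

In case (a), the exceptional $B_i$ have $C_i=1$. For the others, each $v\in L^\perp\cap B_i$ preserves both $\cB_0$ and $Y_v$, and so fixes $p$. These $v$ generate $C_i$.

In case (b) there are no exceptional $B_i$. For each $s'\in[s]\cap(B_i\cup\{s\})$, the graph $(B_i\cup\{s\})\setminus\{s'\}$ is connected. The same argument, with $\la s'\ra$ and $\Fix(s')$ in place of $M$ and $\cB_0$, shows that the $Y_v$ for its vertices project to one vertex $p(s')$ of $\Fix(s')$.

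Let $e=\{s',v\}$ be an edge in $B_i\cup\{s\}$. If $m_e=2$, then $v$ preserves $\Fix(s')$ and $Y_v$, so it fixes $p(s')$. If $e$ is large, any fixed point of $G(e)$ lies in $\Fix(s')\cap Y_v$, so it equals $p(s')$. Applying this along odd edges gives $p(s')=p(s)$ for all $s'$. Thus all these groups $G(e)$ fix $p(s)$. So does $C_i$, which consists of ribbons. This proves the claim.

Hence each nontrivial $C_i/Z$ is conjugate into some $C_j'/Z$, and the same holds with the bases exchanged. Free factors are malnormal, so the two families of nontrivial factors agree up to conjugacy. Comparing ranks gives $|N_0|=|N_0'|$. There is therefore an automorphism of $C/Z$ which takes $N_0$ onto $N_0'$ and is a conjugation on each $C_i/Z$. Write it as a product of Fouxe-Rabinovitch generators.

Each of these is induced by an automorphism of $G$ which fixes $M$ and is realised by moves. The first two kinds are inversions and transvections. For the third kind, conjugate $B_i$ by the given element $w$. If $w\in N_0$, or $w\in C_j$ with $j\ne i$, this is a product of twists; in case (b), slide $B_i$. If $w\in C_i$, compose conjugation of all of $G$ by $w$ with conjugation by $w^{-1}$ of the other $B_j$ and of $N_0$.

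The product of these automorphisms takes $N_0$ to $N_0'$ modulo $Z$. Transvections by elements of $Z$ finish the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pcomp}]
By the first two subsections, we may assume that $S$ and $U$ have the same large edge subgroups, and that the large edges of $\Delta_U$ are $S$--standard pairs.

Let $u\in U$ be right-angled, with a set $L$ of at least two neighbours. Then $L$ is independent and $C(u)=\la u\ra\times G(L)$, so $u$ is CNVA. The homomorphism $\chi_u$ kills the large edge subgroups, hence also the wall words of $S$, and $\chi_u(u)=1$. By Proposition \ref{Pcnva}, either $u^{\pm1}$ is an $S$--reflection, or $u$ is of kind (d).

In the second case, conjugate $S$ so that $C(u)=\la w_0\ra\times G(L')$, where $L'=N^\perp$ for an independent set $N\subset S$ with $|N|\geq2$. Then $G(L)$ and $G(L')$ have the same commutator subgroup. Taking centralisers with Lemma \ref{Lfree} gives $G(L^\perp)=G(L'^\perp)$, and this group is nonabelian. Take centralisers again. Since $L=\{u\}^\perp$ and $L'=N^\perp$, we have $L^{\perp\perp}=L$ and $L'^{\perp\perp}=L'$, so $G(L)=G(L')$.

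Lemma \ref{Lexch}(a) now turns $u$ into an $S$--reflection without spoiling anything already achieved. Repeating this, and inverting right-angled vertices where necessary, we make all nonterminal vertices of $\Delta_U$ into $S$--reflections.

Let $u$ be a right-angled terminal vertex, with neighbour $s$. Conjugate $S$ so that $s\in S$. If a vertex $s'\in[s]\setminus\{s\}$ separates one of the two graphs, take a component of its complement which does not contain $s$, and slide it to $s$ along odd edges. This increases the number of components of the complement of $s$. So after finitely many slides Lemma \ref{Lexch}(b) applies, and it turns $u$ into an $S$--reflection.

In the end $U$ consists of $S$--reflections. No $\chi_s$ vanishes on $U$, so the two bases have the same reflections. They therefore have the same standard pairs of label 2, these being the commuting pairs. For each basis, the standard pairs generating a large edge subgroup $P$ form one $P$--conjugacy class. The two classes meet, so they are equal. Thus the bases are compatible.

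If $U$ consists of $S$--reflections at the outset, then no element of $U$ is $S$--hyperbolic and all the signs above are positive. So no move is used.
\end{proof}

\section{Circuits in the graph $\Theta$}\label{sCirc}

Let $\Theta$ be the bipartite graph whose vertices are the reflections and the edge subgroups, with $r$ joined to $P$ when $r\in P$. Give this edge the length $(\pi-\pi/m)/2$, where $m$ is the label of $P$. We identify $P$ with the rank 2 vertex which it fixes. Then $\Theta$ is homotopy equivalent to the union $\mathbb F\subset\D$ of the trees $F_r$.

Each chamber $gK$ gives a subdivided copy $g\Delta$ of $\Delta$ in $\Theta$. A closed walk in such a copy is \emph{basic}. A closed walk is a \emph{consequence} of a family of closed walks if it is a product of conjugates of them in $\pi_1(\Theta)$.

\begin{defn}
A closed walk in $\Theta$ is \emph{irreducible} if it is not a consequence of strictly shorter closed walks. Such a walk is necessarily a simple circuit.
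\end{defn}

\begin{prop}\label{PGB}
\begin{itemize}
\item[(i)] Every closed walk $\Sigma$ is a consequence of basic closed walks of length at most $|\Sigma|$.
\item[(ii)] Let $\Sigma=(P_1,r_1,\dots,P_n,r_n)$ be irreducible. Then cyclically consecutive $r_i$ form standard pairs, and the closed walk $(r_1,\dots,r_n)$ in $\Lambda$ lifts to a closed walk in $\widehat\Lambda$.
\end{itemize}
\end{prop}

\begin{proof}
Only finitely many lengths lie below a given bound. By induction, we may therefore assume in (i) also that $\Sigma$ is irreducible. We have $n\ge3$, since two trees share at most one point. Join $P_i$ to $P_{i+1}$ by the geodesic in $F_{r_i}$. This gives a closed polygon in $\D$, whose \emph{apexes} are the $P_i$.

The polygon is simple. Otherwise two nonconsecutive trees $F_{r_i}$ and $F_{r_j}$ meet at a vertex $P$. The path $(r_i,P,r_j)$ has length less than $\pi$, while each arc of $\Sigma$ from $r_i$ to $r_j$ has length at least $\pi$. So $\Sigma$ would be a consequence of two shorter walks.

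Fill the polygon by a reduced disc diagram $R$. The boundary of a face $f$ gives a basic closed walk, whose length $|f|$ is the angle at the centre of $f$. The walk $\Sigma$ is a consequence of these walks. Interior vertices of $R$ have angle at least $2\pi$. An apex of label $m$ has angle at least $\pi/m$. The other boundary vertices have angle at least $\pi$, because the polygon is geodesic there. Gauss--Bonnet gives
\begin{equation}\label{GB}
\sum_f\bigl(|f|-2\pi\bigr)\ \le\ |\Sigma|-2\pi .
\end{equation}
Each term on the left is nonnegative, so $|f|\le|\Sigma|$. This proves (i).

Since $\Sigma$ is irreducible, some face $f_0$ is not a consequence of walks shorter than $\Sigma$. Then $|f_0|=|\Sigma|$, so equality holds in \eqref{GB} and in every estimate used for it. Hence all other faces are Euclidean, and each apex lies in a single quadrilateral. The remaining vertices of ranks 1 and 2 have angle $2\pi$ in the interior and $\pi$ on the boundary. In particular $R$ is tiled by its faces, and (F1)--(F3) apply. The chamber at an apex shows that consecutive $r_i$ form a standard pair.

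We claim that all faces other than $f_0$ are squares. If not, then by (F3) some Euclidean triangle is adjacent to $f_0$. So the type of $f_0$ contains two consecutive edges of a Euclidean triangle of $\Delta$. Replacing them by the third edge shortens the walk. Thus $f_0$ is a consequence of a shorter walk and of a walk of length $2\pi$. This forces $|f_0|=2\pi$, and now (F3) shows that every face is a triangle.

Let $R$ have $\nu_0$ interior rank 2 vertices, $\nu_1$ interior sides and $\nu_2\ge2$ faces. Then $\nu_0-\nu_1+\nu_2=1$. By (D5) there are no extremal corners on the boundary, so by (F1) there are $2\nu_0$ in all. A face with $j$ interior sides has at least $j-2$ extremal corners, by (F2). When $j=1$ it has none, which is one more than this bound. The $n$ apexes lie in $n$ distinct faces with $j=1$. Summing over the faces gives
\[2\nu_0\ \ge\ 2\nu_1-2\nu_2+n,\]
that is, $n\le2$. This contradiction proves the claim.

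A rank 2 vertex of $R$ which is not an apex lies in two different faces. One of them is a square, so the vertex has label 2. We can now map the dual complex of the tiling to $X$. A face goes to its chamber. The edge dual to an interior side goes to the path from $g$ to $gs^k$. The 2--cell dual to an interior vertex goes to the rectangle $s^kt^l=t^ls^k$.

The dual complex is simply connected, so the map lifts to $\widehat X$. The faces along the $i$th side of the polygon give a path in $X(r_i)$, which lifts into a single lift of $X(r_i)$. Consecutive lifts meet at the vertex given by the face at their common apex. This proves (ii).
\end{proof}

\begin{prop}\label{Pgen}
The irreducible circuits of $\Theta$ which lie in $\Delta$ normally generate $\pi_1(\Delta)$.
\end{prop}

\begin{proof}
Send each point of $\D$ other than the centre of $K$ to the direction of the geodesic from that centre to it. This is a continuous map to the link $\Delta$. It restricts to a retraction $\mathbb F\to\Delta$ which kills the loops in every other chamber, because those chambers are contractible and miss the centre of $K$.

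Suppose that a closed walk in $\Delta$ is not irreducible in $\Theta$. By Proposition \ref{PGB}(i), it is a consequence of strictly shorter basic walks. Applying the retraction shows that it is a product of conjugates, in $\pi_1(\Delta)$, of strictly shorter walks in $\Delta$. The result follows by induction on length.
\end{proof}

\section{Automorphisms -- Theorems \ref{T1} and \ref{T2}}\label{sAut}

\begin{prop}\label{Ptwist}
Compatible bases $S$ and $U$ are related by twists.
\end{prop}

We form $X$ using $S$. Pivots and the elements $x_J$ will refer to $U$. The metric graph $\Theta$ and the graph $\Lambda$ are the same for both bases. Apply Proposition \ref{Pgen} to $U$ and Proposition \ref{PGB}(ii) to $S$. They show that the inclusion $\Delta_U\subset\Lambda$ lifts to $\widehat\Lambda$. So there are lifts $X_u\subset\widehat X$ of the $X(u)$, for $u\in U$, such that $X_u$ meets $X_v$ whenever $u$ and $v$ are adjacent. We call such a family a \emph{configuration}.

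Let $\widehat G$ be the group of all lifts to $\widehat X$ of elements of $G$. It acts simply transitively on the vertices. For $J=\{u\}$ put $A_J=X_u$. For a large edge $J=\{u,v\}$, let $A_J$ be the line $X_u\cap X_v$. Let $\hat x_J$ be the lift of $x_J$ which preserves $A_J$, and write $\hat u$ for $\hat x_{\{u\}}$.

The hyperplanes labelled $G(J)$ which cross $A_J$ form a linearly ordered family $\cH_J$, and $\hat x_J$ shifts it by one step. Counting them defines a height function $h_J$ on the vertices, up to an additive constant, with $h_J\circ\hat x_J=h_J+1$. The product structures in Lemma \ref{Lrib}, and the description of the labels of crossing hyperplanes, give the following.

\begin{itemize}
\item[(H1)] If $I$ and $J$ are orthogonal, every member of $\cH_I$ crosses every member of $\cH_J$. Otherwise no two cross.
\item[(H2)] If $u\in J\cup J^\perp$, every member of $\cH_J$ crosses $X_u$. Otherwise $h_J$ is constant on $X_u$, with a value which we denote by $h_J(u)$. Adjacent vertices of the second kind have the same value.
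\item[(H3)] If $u\in J\cup J^\perp$ and $u^*=x_J^{-1}ux_J$, then $\hat x_JX_{u^*}=X_u$ and $\hat u\hat x_J=\hat x_J\widehat{u^*}$. If also $J\ne\{u\}$, then $h_J\circ\hat u=h_J$.
\end{itemize}

\begin{lemma}\label{Lgen}
The elements $\hat x_J$ generate $\widehat G$.
\end{lemma}

\begin{proof}
Let $H$ be the subgroup which they generate. Suppose that $u,v\in U$ and $gvg^{-1}=u$. Then $g$ is a $U$--ribbon, so by (H3) it has a lift $\hat g\in H$ with $\hat gX_v=X_u$.

A neighbour of $X_u$ in $\widehat\Lambda$ lies over a standard pair $\{u,r\}$. By compatibility, $u=gvg^{-1}$ and $r=gv'g^{-1}$ for some edge $\{v,v'\}$ of $\Delta_U$. So this neighbour is $\hat gX_{v'}$. Since $\widehat\Lambda$ is connected, all its vertices are $H$--translates of the $X_u$.

Let $\gamma\in\widehat G$. After multiplying by an element of $H$, we have $\gamma X_v=X_u$ for some $u,v$. If $g$ is the image of $\gamma$ in $G$, then $\hat g^{-1}\gamma$ is a deck transformation preserving $X_v$, and so is trivial. Hence $\gamma\in H$.
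\end{proof}

For convex subcomplexes $Y,Y'$ of $\widehat X$, let $\delta(Y,Y')$ be the number of hyperplanes separating them. Among all bases obtained from $U$ by twists, and all their configurations, choose one which minimises $\sum_{u,v}\delta(X_u,X_v)$. Twists preserve compatibility, so we may call this basis $U$.

\begin{lemma}\label{Lshort}
For each pivot $J$, the numbers $h_J(v)$ with $v\notin J\cup J^\perp$ are all equal.
\end{lemma}

\begin{proof}
We prove the lemma first for vertices $J$ and then for large edges. In both cases we begin with a claim: if $v\notin J\cup J^\perp$, then a hyperplane $H$ separating $X_v$ from $A_J$ crosses no member of $\cH_J$. For a vertex $J$ this is clear, since the members of $\cH_J$ lie inside $A_J$.

Let $J=\{s,t\}$, and suppose that $H$ crosses $H_J\in\cH_J$. Follow the geodesic in the tree $H_J$ from $A_J$ to $H$, and let $H'$ be the first hyperplane which it meets. Then $H'$ lies in $\cH_s$ or $\cH_t$, say in $\cH_s$. Since $\widehat X$ is 2--dimensional, $H'$ equals $H$ or is disjoint from it. So $H'$ separates $X_v$ from $A_J\subset X_t$. By (H2), $v\notin\{s\}^\perp$ and $h_s(v)\ne h_s(t)$. This contradicts the lemma for the vertex $s$, and proves the claim.

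It follows that $h_J$ is constant on the side of $H$ containing $X_v$. Hence, if $h_J(v)\ne h_J(w)$, then
\[\delta(X_v,X_w)=|h_J(v)-h_J(w)|+\beta+\delta(X_v,A_J)+\delta(X_w,A_J).\]
Here $\beta$ counts the hyperplanes which separate $X_v$ from $X_w$, cross $A_J$, and do not belong to $\cH_J$. There are no such hyperplanes if $J$ is an edge. If $J$ is a vertex, $\hat x_J$ preserves each of them, together with its two sides.

For every $v\notin J\cup J^\perp$, conjugate $v$ by $x_J^{-h_J(v)}$ and translate $X_v$ by $\hat x_J^{-h_J(v)}$. By (H2) this is a product of twists, and by (H3) the result is a configuration. For a pair $v,w$ as above, the new distance is at most $\beta+\delta(X_v,A_J)+\delta(X_w,A_J)$, so it has strictly decreased. Distances between complexes of equal height do not change. Nor does the sum of the distances from $X_v$ to the $X_u$ with $u\in J\cup J^\perp$, since $\hat x_J$ permutes the latter. By minimality, there is no pair of unequal heights.
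\end{proof}

\begin{proof}[Proof of Proposition \ref{Ptwist}]
Normalise $h_J$ so that the common value in Lemma \ref{Lshort} is zero, making any choice if $U=J\cup J^\perp$. Let $Q_J$ be the convex subcomplex spanned by $h_J^{-1}(0)$. If $J$ is a large edge and $u\in J$, then $h_u$ and $h_{u^*}$ both vanish on $A_J$. So (H3) gives
\begin{equation}\label{hswap}
h_u\circ\hat x_J^{\pm1}=h_{u^*}.
\end{equation}

Suppose that $I\ne J$ are not orthogonal. Then $I$ has a vertex outside $J\cup J^\perp$. By (H1) and (H2), the members of $\cH_I$ lie in $Q_J$. Likewise the members of $\cH_J$ lie in $Q_I$. Therefore
\begin{equation}\label{pp}
h_I(p)\ne0\ \Longrightarrow\ h_J(p)=0\quad\text{for every vertex }p .
\end{equation}
It also follows that $Q_I$ meets $Q_J$. The same is true for orthogonal pivots, by (H1). Each $X_u$ meets each $Q_J$, by (H2). So, by the Helly property of convex subcomplexes, $Q=\bigcap_JQ_J$ meets every $X_u$.

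Fix a vertex $o\in Q$. Let $|g|$ be word length in $\widehat G$ with respect to the $\hat x_J$. We show by induction on $|g|$ that, for $\epsilon=\pm1$,
\[\epsilon\, h_J(go)>0\iff |\hat x_J^{-\epsilon}g|<|g| .\]
This is clear for $g=1$. Suppose that $g=\hat x_J^\epsilon g'$ with $|g'|<|g|$. By induction $\epsilon\, h_J(g'o)\ge0$, so $\epsilon\, h_J(go)>0$.

Conversely, suppose that $\epsilon\, h_J(go)>0$. Write $g=\hat x_I^\eta g'$ with $\eta=\pm1$ and $|g'|<|g|$. We have just seen that $\eta\, h_I(go)>0$. If $I=J$, then $\eta=\epsilon$ and we are done. Otherwise $I$ and $J$ are orthogonal, by \eqref{pp}. By (H3) and \eqref{hswap}, there are pivots $I',J'$ with
\[h_J\circ\hat x_I^\eta=h_{J'},\qquad \hat x_I^\eta\hat x_{J'}^\epsilon=\hat x_J^\epsilon\hat x_{I'}^\eta .\]
By induction, $g'$ has a shortest expression beginning with $\hat x_{J'}^\epsilon$. Hence $g$ has one beginning with $\hat x_J^\epsilon$. This completes the induction.

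Thus $go\notin Q$ for $g\ne1$. As $\widehat G$ is transitive on vertices, $Q=\{o\}$, and so $o$ lies in every $X_u$. If $g\in G$ is the image of $o$, this says that $U\subset gSg^{-1}$. Equality holds because $U$ generates $G$. Finally, conjugation by $g$ is a product of twists.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}
The first assertion is Lemma \ref{Lbasis}. An isomorphism $\varphi\colon G(\Delta')\to G(\Delta)$ carries the vertices of $\Delta'$ to a basis $U$. By Propositions \ref{Pcomp} and \ref{Ptwist}, moves take $U$ to the standard basis. So, after composition with isomorphisms of types (2)--(5), $\varphi$ takes standard generators to standard generators. It is then a graph isomorphism. \qed

\subsection{Proof of Theorem \ref{T2}}
Part (iii) follows from the last sentence of Proposition \ref{Pcomp} and from Proposition \ref{Ptwist}.

For $\Delta\in\cG$, part (i) holds because twists are the only moves which change the graph. For (ii), the component of $\Delta$ in $\Iso(\cG)$ has finitely many objects. The centraliser which occurs in the definition of a transvection is finitely generated, by Lemmas \ref{Lrib} and \ref{Lfree}, so finitely many transvections suffice. The component is therefore a finitely generated groupoid, and its vertex groups are finitely generated.

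Suppose that $\Delta$ is a vertex or an edge, and that $G(\Delta')\cong G(\Delta)$. Then $\Delta'$ is connected and 2--dimensional, and by Lemma \ref{Lbasis} it is not in $\cG$. So it too is a vertex or an edge. The groups of these graphs are pairwise nonisomorphic, and their automorphism groups are finitely generated \cite{GHMR}.

For a disconnected graph, the components give the Grushko decomposition. So (i) follows from the uniqueness of that decomposition, and (ii) follows from \cite{FR}. \qed

\section{Abstract commensurators -- Theorem \ref{T3}}

In this section all graphs have large type, and we give all edges of $\Theta$ the same length $\pi/3$. Propositions \ref{PGB} and \ref{Pgen} remain true. To see this, give each quadrilateral of the diagram $R$ the shape belonging to the label 3. An interior rank 2 vertex lies in at least $2m\ge6$ quadrilaterals. A rank 2 boundary vertex which is not an apex lies in at least $m\ge3$. So \eqref{GB} holds. Equality forces $m=3$ at these vertices, and the rest of the proof is unchanged.

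Let $\Theta_0$ be obtained from $\Theta$ by deleting the reflections which are not CNVA. These have valence one, so no circuit is lost. Primes denote the objects associated with $\Delta'$.

\begin{prop}\label{PPhi}
Suppose that $\Delta$ has no separating vertex or edge. Let $\Phi\colon\Theta\to\Theta_0'$ be a graph isomorphism taking reflections to reflections. Then $\Phi$ is induced by a cellular isomorphism $\D\to\D'$, and $\Delta\cong\Delta'$ as labelled graphs.
\end{prop}

\begin{proof}
The map $\Phi$ preserves irreducible circuits. Every edge of $\Delta$ lies on a circuit, and so, by Proposition \ref{Pgen}, on an irreducible one. By Propositions \ref{PGB}(ii) and \ref{Pgen}, $\Phi$ takes $\Delta$ to a subgraph of $\Lambda'$ which lifts to $\widehat\Lambda'$. We obtain lifts $X_u$ of the complexes $X'(\Phi(u))$, for $u\in S$, and adjacent vertices have intersecting lifts.

Suppose that a hyperplane $H$ separates two of the $X_u$. Then the set $Y$ of those $u$ for which $H$ crosses $X_u$ separates $\Delta$. If the label of $H$ is cyclic, then $|Y|\le1$, since distinct reflections do not commute. If the label is an edge subgroup $P$, then $Y\subset\Phi^{-1}(P)$. Nonadjacent generators have no common fixed point in $\D$, by Lemma \ref{Lfree}, and adjacent generators have only one. So $Y$ is contained in an edge. Both cases contradict the hypothesis.

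The $X_u$ therefore meet pairwise, and so have a common vertex. That is, $\Phi(\Delta)$ lies in a single copy $g'\Delta'$. The same holds for each $\Phi(g\Delta)$. Let $\Delta(g)\subset\Delta'$ be the corresponding subgraph. It is isomorphic to $\Delta$. It is also full, since two generators are adjacent exactly when they have a common neighbour in $\Theta$.

Suppose that $\Delta'=\Delta_1\cup\Delta_2$ is a proper decomposition along a vertex or an edge. Each $\Delta(g)$ lies in $\Delta_1$ or in $\Delta_2$. For $s\in S$, the chambers $g$ and $gs$ share at least two rank 2 vertices. So $\Delta(g)$ and $\Delta(gs)$ share two edges, and lie on the same side. Thus all the $\Delta(g)$ lie on one side. But every edge subgroup of $G(\Delta')$ is in the image of $\Phi$, a contradiction.

Hence $\Delta'$ has no separating vertex or edge, and the argument applies to $\Phi^{-1}$ as well. So $\Phi$ induces a bijection between chambers. A rank 1 vertex is determined by any two of its rank 2 neighbours, as the midpoint of the segment between them in a tree $F_r$. It follows that $\Phi$ induces a cellular isomorphism. This preserves labels, since the link of a vertex of label $m$ has girth $2m$.
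\end{proof}

\subsection{Proof of Theorem \ref{T3}}
The \emph{intersection graph} of $G(\Delta)$ has a vertex for each commensurability class of cyclic subgroups generated by CNVA elements. Two classes are joined if they have commuting representatives. An abstract commensurator induces an isomorphism of intersection graphs. The elliptic classes span $\Theta_0$. We quote two results from \cite[\S1.3 and \S1.9]{HOV}.
\begin{itemize}
\item Part (i) holds if one of the two graphs is complete, in particular if one is $\Delta_{333}$.
\item If neither graph is a tree or $\Delta_{333}$, then every isomorphism of intersection graphs preserves the three kinds of vertex: reflections, centres of edge subgroups, and hyperbolic classes.
\end{itemize}
If $\Delta'$ were a tree, its intersection graph would be $\Theta_0'$, by Proposition \ref{Pcnva}. This has no circuits, by Proposition \ref{PGB}(i), whereas $\Theta$ does. So $\Delta'$ is not a tree, and (i) follows from Proposition \ref{PPhi}.

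For (ii) we follow Crisp's argument. A commensurator $\varphi$ of $G$ induces an automorphism $\Psi$ of $\D$ with $\Psi(hp)=\varphi(h)\Psi(p)$, for all $h$ in the domain of $\varphi$. After composing with an inner automorphism and a graph automorphism, we may assume that $\Psi$ fixes $K$ pointwise. By \cite[Proposition 40]{Cr}, an automorphism of the link of $G(e)$ which fixes the edge given by $K$ pointwise is either trivial or induced by inverting both generators. So, after inverting all generators if necessary, $\Psi$ is trivial on one such link.

Suppose that $\Psi$ fixes $gK$ pointwise and is trivial on the link of $gG(e)$, and let $s\in e$. Then $\Psi$ preserves each chamber $gs^kK$, and fixes the star of $s$ in the corresponding copy of $\Delta$. By hypothesis it fixes these chambers pointwise. By the quoted proposition, it is then trivial on the link of $gG(e')$ for every edge $e'$ containing $s$. By connectedness, $\Psi$ is the identity.

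Thus $\varphi(h)K=hK$ for all $h$ in the domain of $\varphi$, and $\varphi$ is trivial. So $\Aut(G)\to\Comm(G)$ is onto. It is injective by \cite[Section 4]{Cr}. \qed

\end{document}
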